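\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\O{{\mathcal O}}
\def\area{{\rm area}}
\def\diag{{\rm diag}}

\title{Non-ergodic interval exchanges with algebraic lengths.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct minimal interval exchange transformations which have algebraic lengths and are not uniquely ergodic. The lengths may be taken in any totally real field of large enough degree that has a quadratic subfield, and there may be arbitrarily many ergodic measures. Thus Boshernitzan's theorem that minimality implies unique ergodicity over quadratic fields does not extend to all number fields. As an application we obtain divergent Teichm\"uller rays whose vertical foliations are arational and have algebraic periods.
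\end{abstract}

\section{Introduction}

An \textbf{interval exchange} cuts a half-open interval into finitely many subintervals and rearranges them by translations. It is \textbf{minimal} if every orbit is dense, and \textbf{uniquely ergodic} if it preserves only one probability measure. We say that it is \textbf{defined over} a field $K \subset \R$ if the lengths of the subintervals lie in $K$.

\begin{theorem} \label{main}
There is a constant $d_0$ with the following property. Let $K \subset \R$ be a totally real number field of degree at least $d_0$ which contains a quadratic field. Then for every $k \geq 2$ there is a minimal interval exchange, defined over $K$, with at least $k$ ergodic invariant probability measures.
\end{theorem}

For instance, $K$ can be generated by the square roots of finitely many primes. Some hypothesis on $K$ is necessary. An interval exchange defined over $\Q$ is periodic, and Boshernitzan \cite{bosh} proved that a minimal one whose lengths span a $\Q$--vector space of dimension two is uniquely ergodic. This covers all quadratic fields, over which Boshernitzan and Carroll \cite{boshcarroll} also proved an analogue of Lagrange's theorem on continued fractions. See McMullen \cite{cascades} for more on foliations with periods in a number field.

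Minimal interval exchanges that are not uniquely ergodic go back to Veech \cite{veech69}, Keynes--Newton \cite{keynesnewton} and Keane \cite{keane77}. They are exceptional: by Masur \cite{masur82} and Veech \cite{veech82} they form a set of measure zero. In the classical constructions one prescribes a rapidly growing sequence of integers and obtains the lengths as limits, with no means of making these limits algebraic. Boshernitzan's theorem, together with the expectation that algebraic numbers behave like typical ones, raises the question of whether \emph{every} minimal interval exchange with algebraic lengths is uniquely ergodic. As far as we know this question has remained open. Theorem \ref{main} answers it in the negative.

We will deduce Theorem \ref{main} from a statement about surfaces.

\begin{theorem} \label{mainsurface}
For $K$ and $k$ as in Theorem \ref{main}, there is a closed translation surface, with all absolute and relative periods in $K + i\Q$, which has no vertical saddle connection and is the union of $k$ disjoint measurable sets of equal area, each invariant under the vertical flow.
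\end{theorem}

Here and below, statements about measurable sets hold up to sets of area zero. A foliation without saddle connections is arational. Masur \cite{masur92} showed that a Teichm\"uller ray diverges in moduli space if its vertical foliation is not uniquely ergodic, so we have the following.

\begin{corollary}
There is an arational measured foliation with algebraic periods, on a closed surface, such that every Teichm\"uller ray with this vertical foliation diverges in moduli space.
\end{corollary}

\begin{remark}
We make no effort to optimize $d_0$, and our surfaces have very large genus. The method says nothing about fields of small degree, such as cubic fields.
\end{remark}

\subsection{Plan of the paper}

Part of our construction resembles the method used by Leininger and Schleimer \cite{ls} to connect ending laminations. They begin with an orientable foliation and add marked points, whose positions they control through relative periods. They push these points around filling curves transverse to the foliation, and they return to closed surfaces by taking branched covers. We also use marked points and branched covers, with the aim of controlling the arithmetic of the relative periods. None of the theorems of \cite{ls} is needed.

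In Section \ref{prelim} we describe foliations by infinite sequences of twists about two filling multicurves. In Section \ref{marked} we mark points that travel once around a curve at each stage, while the curve itself is twisted many times. A suitable cover branched over these points and the zeros is minimal and not ergodic. This mechanism for non-ergodicity is that of Veech \cite{veech69} and Masur--Smillie \cite{masursmillie}.

The difficulty is that the twisting numbers must grow while the periods, including those of the marked points, remain algebraic. Each period is the sum of an infinite series, and we arrange for all of these series to telescope. The twisting numbers will be $\gamma u^{2n} + \bar\gamma u^{-2n}$, where $u$ is a quadratic unit. The periods at stage $n$ will be combinations of three terms of the sequence $u^{-n^2}v^{-n}$, where $v$ is a unit of $K$. In Section \ref{periods} we find the solutions of this form for a single curve.

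In Section \ref{graph} we assemble many such curves into a surface. For this we need a positive symmetric integer matrix of intersection numbers that satisfies prescribed linear equations. We obtain it by making $v$ much larger than its Galois conjugates. Using a dominant conjugate to force positivity is an idea of Lind \cite{lind}, and Pankau \cite{pankau} used a version of it to produce intersection matrices.

\section{Preliminaries} \label{prelim}

\subsection{Translation surfaces}

A \textbf{translation surface} is a closed connected Riemann surface $S$ with a nonzero holomorphic $1$--form and a nonempty finite set of marked points containing the zeros. Its \textbf{periods} are the integrals of the form along paths between marked points. A \textbf{saddle connection} is a straight segment between marked points. If there is no vertical saddle connection, then every vertical half-leaf that does not end at a marked point is dense. In that case the first return map of the vertical flow to a horizontal segment is a minimal interval exchange; see \cite{keane75,mt}.

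\subsection{Twisting systems}

Let $\Gamma$ be a finite connected bipartite graph with vertex set $V_0 \sqcup V_1$. We allow multiple edges, and we fix a cyclic order on the edges at each vertex. The vertices should be thought of as curves, and the edges as their points of intersection. A sum over $c' \sim c$ has one term for each edge joining $c$ to a vertex $c'$.

A \textbf{twisting system} on $\Gamma$ assigns to each $c \in V_i$ the following data:
\begin{itemize}
\item real numbers $x_c(n) > 0$, called \textbf{widths}, for $n \geq 0$ with $n \equiv i \pmod 2$, and
\item integers $d_c(n) \geq 1$, called \textbf{twisting numbers}, for $n \geq 1$ with $n \not\equiv i \pmod 2$.
\end{itemize}
We require that
\begin{equation} \label{E:widths}
x_c(n-1) = x_c(n+1) + d_c(n) X_c(n), \qquad \mbox{where } X_c(n) = \sum_{c' \sim c} x_{c'}(n).
\end{equation}
We also choose a positive rational number $y_c(i)$ for each $c \in V_i$, and define \textbf{heights} by
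\begin{equation} \label{E:heights}
y_c(n+1) = y_c(n-1) + d_c(n) Y_c(n), \qquad \mbox{where } Y_c(n) = \sum_{c' \sim c} y_{c'}(n).
\end{equation}
If $c'$ is adjacent to $c$, the recurrences for $c'$ give $x_{c'}(n) \geq x_c(n+1)$ and, for $n \geq 2$, $y_{c'}(n) \geq y_c(n-1)$. Therefore
\begin{equation} \label{E:compare}
X_c(n) \geq x_c(n+1) \quad \mbox{ and } \quad Y_c(n) \geq y_c(n-1) \qquad (n \geq 2).
\end{equation}
In particular, the widths tend to $0$ and the heights tend to $\infty$.

Put $z_c(n) = ((-1)^{n+1} x_c(n), y_c(n)) \in \R^2$. The two recurrences become
\begin{equation} \label{E:vectors}
z_c(n+1) = z_c(n-1) + d_c(n) \sum_{c' \sim c} z_{c'}(n).
\end{equation}
At \textbf{stage} $n \geq 0$, give each vertex $c$ whichever of $z_c(n)$, $z_c(n+1)$ is defined, and call it $z_c$. Give each edge $cc'$ the parallelogram spanned by $z_c$ and $z_{c'}$. One of these vectors points up and to the left, and the other up and to the right. For each $c$, glue the parallelograms at $c$ along their sides parallel to $z_c$, by translations and in the given cyclic order. They form an annulus, the \textbf{cylinder} of $c$. Every side is glued exactly once, so we obtain a translation surface $S_n$. We mark all corners of the parallelograms.

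The next lemma is the usual retiling of a cylinder after a Dehn twist; compare \cite{penner} and the staircase moves of \cite{du}.

\begin{lemma} \label{retile}
There is an isomorphism $S_{n-1} \to S_n$ of translation surfaces with marked points. For every vertex $c$ for which $z_c(n-1)$ is defined, it takes the cylinder of $c$ to the cylinder of $c$.
\end{lemma}

\begin{proof}
The cylinders in question cover $S_{n-1}$ and have disjoint interiors. Fix one. Let $L$ be the bi-infinite broken line obtained by concatenating the vectors $z_{c'}(n)$, $c' \sim c$, in their cyclic order. It is invariant under translation by $\zeta = \sum_{c' \sim c} z_{c'}(n)$. The cylinder is the quotient by $\zeta$ of the strip between $L$ and $L + z_c(n-1)$.

By \eqref{E:vectors}, the second boundary line equals $L + z_c(n+1)$. The vectors $z_c(n-1)$ and $z_c(n+1)$ lie in one open upper quadrant, and the segments of $L$ point into the other. Hence the parallelograms $I + [0,1]z_c(n+1)$, where $I$ runs over the segments of $L$, tile the same strip. The side opposite to $I$ has changed by a multiple of $\zeta$, and so is unchanged in the quotient. Thus the new parallelograms are glued as in $S_n$.
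\end{proof}

We identify all of the $S_n$ with a single surface $S$, the \textbf{surface of the twisting system}. If the widths lie in a field $K$, then the periods of $S$ lie in $K + i\Q$.

\begin{lemma} \label{nosaddle}
The surface of a twisting system has no vertical saddle connection.
\end{lemma}

\begin{proof}
At every stage, a vertical ray going up from a marked point enters some parallelogram at its bottom corner. It stays in the interior for a length at least the smaller of the two heights of the spanning vectors. These heights tend to infinity.
\end{proof}

\subsection{Fields and units} \label{fields}

From now on $K \subset \R$ is a totally real field containing a quadratic field $F$, and $D = [K:F]$. We write $\O_K$ and $\O_F$ for the rings of integers, $a \mapsto \bar a$ for the nontrivial automorphism of $F$, and $\delta>1$ for the square root of the discriminant of $F$. An embedding $\sigma : K \to \R$, written $a \mapsto a^\sigma$, is \textbf{even} if it fixes $F$ and \textbf{odd} otherwise. There are $D$ embeddings of each kind. The inclusion $K \subset \R$ is the identity embedding.

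Elements of $\delta^{-1}\O_F$ have integer trace. Those of trace $1$ form an arithmetic progression with difference $1/\delta$, and none of them equals $1$. Fix three consecutive terms
\[ 0 < \gamma_1 < 1 < \gamma_2 < \gamma_3 . \]
The letter $\gamma$ always denotes one of these. We have $\bar\gamma = 1 - \gamma$, so $\bar\gamma$ \emph{takes both signs}.

The three ratios $\bar\gamma/\gamma$ are distinct. So the vectors $(\gamma^2, \gamma\bar\gamma, \bar\gamma^2)$ span $F^3$, and the vectors $(\gamma, \bar\gamma)$ span $F^2$. Fix an integer $\kappa \geq 1$ such that the $\O_F$--spans of these two families contain $\kappa\O_F^3$ and $\kappa\O_F^2$, respectively. Fix a unit $u > 1$ of $\O_F$ with $u\bar u = 1$ and $u \equiv 1 \pmod{\kappa\delta^2}$. Put
\[ q = u^4 \quad \mbox{ and } \quad d_\gamma(n) = \gamma u^{2n} + \bar\gamma u^{-2n} . \]
The numbers $d_\gamma(n)$ are integers, and they tend to $+\infty$ exponentially.

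Next fix a totally positive unit $v_0 \in \O_K$ with $v_0 \equiv 1 \pmod{\kappa\delta^2}$ such that
\begin{itemize}
\item $v_0^\sigma > 1$ for even $\sigma$, and $v_0^\sigma < 1$ for odd $\sigma$;
\item $v_0^{-2/D} < v_0^\sigma < v_0^{2/D}$ for every $\sigma$ other than the identity.
\end{itemize}
These inequalities define an open cone in the hyperplane of logarithm vectors with sum zero. The cone is nonempty: take the entry $1$ at the identity, a small positive entry at the other even embeddings, and equal entries at the odd ones. By Dirichlet's unit theorem some unit has its logarithm vector in the cone, and a suitable power of that unit will do.

For a large integer $s$, we set
\[ v = v_0^s, \qquad \theta = v^{-2}, \qquad \rho = v^{2/D}. \]
As $s \to \infty$, we have $\theta^\sigma \to 0$ for even $\sigma$ and $\theta^\sigma \to \infty$ for odd $\sigma$. For every $\sigma$ we have $0 < \theta^\sigma \leq \rho^2$.

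\subsection{Moderate quantities}

We call an object \textbf{fixed} if it does not depend on $s$. A real quantity is \textbf{moderate} if, for all large $s$, its absolute value is at most $A\rho^C$, where $A$ is fixed and $C$ is an \emph{absolute} constant, independent of $K$. An element of $K$ is \textbf{totally moderate} if all of its conjugates are moderate. The same terms apply entrywise to vectors and matrices.

A polynomial in $\theta$ of absolutely bounded degree, with fixed coefficients in $K$, is totally moderate. The conjugates of $v^{\pm1}$ are moderate, except for $v$ itself. Since $v = \rho^{D/2}$, any given moderate quantity is $o(v)$ once $D$ exceeds an absolute constant. This is where $d_0$ comes from.

\section{Marked points and branched covers} \label{marked}

The sequence $\xi$ in the next proposition is the horizontal part of a relative period. It records the position of marked points that move once around the cylinder of $c$ each time that cylinder is twisted.

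\begin{proposition} \label{cover}
Suppose that a twisting system has a vertex $c \in V_0$ of valence at least two, with $d_c(n) \geq 2$ for all odd $n$ and $\sum_n 1/d_c(n) < \infty$. Suppose there are numbers $0 < \xi(n) < x_c(n)$, for even $n \geq 0$, such that
\begin{equation} \label{E:xi}
\xi(n-1) = \xi(n+1) + X_c(n).
\end{equation}
If the widths and the numbers $\xi(n)$ lie in $K$, then for every $k \geq 2$ there is a translation surface with the properties stated in Theorem \ref{mainsurface}.
\end{proposition}

\begin{proof}
Replace $c$ by two vertices $a$ and $b$, each joined to the other vertices exactly as $c$ was. Put
\[ x_a = \xi, \quad d_a = 1, \qquad x_b = x_c - \xi, \quad d_b = d_c - 1 . \]
Since $x_a + x_b = x_c$, no sum $X_{c'}$ has changed, and $X_a = X_b = X_c$. Thus we have a twisting system on a new graph $\Gamma'$.

Give $a$ and $b$ the cyclic order of $c$ and half of its initial height. At the other vertices, replace each edge to $c$ by an edge to $a$ followed by an edge to $b$. The surface $S'$ of the new system is then the old surface with additional marked points, along which the cylinder of $c$ has been cut in two.

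Choose an edge $e$ from $a$ to a vertex $c'$.

\begin{claim}
The areas of the parallelogram of $e$ at the successive stages have finite sum.
\end{claim}

\begin{proof}[Proof of claim]
Let $m \geq 4$ be even. By \eqref{E:widths} and \eqref{E:compare},
\[ x_a(m) \leq 2X_a(m+1) \quad \mbox{ and } \quad x_b(m) \geq d_b(m+1) X_a(m+1). \]
By \eqref{E:heights} and \eqref{E:compare},
\[ y_a(m) \leq 2Y_a(m-1) \quad \mbox{ and } \quad y_b(m) \geq d_b(m-1) Y_a(m-1). \]
At stages $m-1$ and $m$, the parallelogram of $e$ has area $x_a(m) y_{c'} + y_a(m) x_{c'}$, where $x_{c'}$ and $y_{c'}$ are taken at the appropriate time. The same expression with $b$ in place of $a$ is the area of another parallelogram, so it is at most $\area(S')$. The area for $e$ is therefore at most $2\,\area(S')/\min\{d_b(m-1), d_b(m+1)\}$, which is summable.
\end{proof}

Now let $\hat\Gamma$ be the $k$--fold cover of $\Gamma'$ whose vertices are those of $\Gamma'$ with a label $j \in \Z/k$. The lifts of $e$ join $(a,j)$ to $(c',j+1)$, and the lifts of all other edges preserve labels. Since $a$ has valence at least two, $\Gamma' - e$ is connected, and hence so is $\hat\Gamma$. Lift the cyclic orders, widths, heights and twisting numbers. The surface $\hat S$ of the lifted system is a cyclic branched cover of $S'$. Its periods lie in $K + i\Q$, and it has no vertical saddle connection by Lemma \ref{nosaddle}.

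Let $A_n^j \subset \hat S$ be the union of the stage $n$ cylinders of the vertices that have label $j$ and lie over $V_i$, where $i \equiv n \pmod 2$. For fixed $n$, these $k$ sets partition $\hat S$ into parts of equal area. By Lemma \ref{retile}, $A_n^j$ is also the union of the stage $n+1$ cylinders of the same vertices. So $A_n^j$ and $A_{n+1}^j$ are both unions of stage $n+1$ parallelograms, and they differ only in parallelograms lying over $e$. By the claim, $A_n^j$ converges in measure to a set $A^j$. The sets $A^j$ again partition $\hat S$ into parts of equal area.

Two parallelograms that are glued along a side correspond to edges with a common vertex. If neither edge lies over $e$, then all of their endpoints have the same label. Thus the boundary of $A_n^j$ lies in the sides of the $k$ stage $n$ parallelograms over $e$. Let $l_n$ be the total horizontal width of these sides, so that $l_n \to 0$. The vertical flow $\phi_t$ satisfies
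\[ \area\big(\phi_t(A_n^j) \,\triangle\, A_n^j\big) \leq |t|\, l_n . \]
Letting $n \to \infty$ shows that each $A^j$ is invariant.
\end{proof}

\section{Periods and polynomials} \label{periods}

We now look for algebraic solutions of \eqref{E:widths} at a single vertex, ignoring the rest of the graph.

\subsection{The recurrence}

Let $m_n = u^{-n^2} v^{-n}$. For a polynomial $f = f_0 + f_1 t + \cdots \in K[t]$, define
\[ \langle f \rangle_n = \sum_j f_j\, m_{n+2j} \in K . \]
Since $m_{n+1}/m_n \to 0$, we have $\langle f \rangle_n / m_n \to f_0$ as $n \to \infty$.

Given $\gamma$, put
\[ g = u\gamma\theta \quad \mbox{ and } \quad h = u\bar\gamma . \]
A \textbf{$\gamma$--pair} is a pair $(w,p)$ of polynomials in $K[t]$, of degree at most two, such that
\begin{equation} \label{E:pair}
(1-t)\, w(t) = g\, p(t/q) + h\, t\, p(qt).
\end{equation}
The $\gamma$--pairs form a vector space over $K$. Note that $w_0 = g p_0$.

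\begin{lemma} \label{recurrence}
If $(w,p)$ is a $\gamma$--pair, then for all $n$
\[ \langle w \rangle_{n-1} = \langle w \rangle_{n+1} + d_\gamma(n) \langle v^{-1} p \rangle_n . \]
\end{lemma}

\begin{proof}
From the definition of $m_n$,
\[ u^{2n} m_{n+2j} = u v^{-1} q^{-j}\, m_{n-1+2j} \quad \mbox{ and } \quad u^{-2n} m_{n+2j} = u v\, q^{j}\, m_{n-1+2(j+1)} . \]
Hence $d_\gamma(n) \langle v^{-1}p \rangle_n = \langle g\, p(t/q) + h\, t\, p(qt) \rangle_{n-1}$. On the other hand, $\langle w \rangle_{n-1} - \langle w \rangle_{n+1} = \langle (1-t) w \rangle_{n-1}$.
\end{proof}

\subsection{Nine pairs}

Expanding both sides of \eqref{E:pair} shows that the following are $\gamma$--pairs:
\begin{align*}
p^1 &= (g/q + qh) - (g+h)t, & w^1 &= g(g/q + qh) + qh(g+h)t, \\
p^2 &= (1 - t/q)(1 - qt), & w^2 &= g(1 - t/q^2) + ht(1 - q^2 t).
\end{align*}
We define a third by
\begin{equation} \label{E:third}
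(w^3,p^3) = \delta(q-1)\,(w^1,p^1) + \delta(qh - g)\,(w^2,p^2).
\end{equation}
Both coefficients here lie in $\O_K$. A direct computation gives
\begin{equation} \label{E:p3}
p^3 = \delta\,(1-t)\big[\,qh(q - t) - g(q^{-1} - t)\,\big].
\end{equation}
The factor $1-t$ is what will make the position of the marked points algebraic.

We call the nine indices $\tau = (\gamma,i)$, $i \in \{1,2,3\}$, \textbf{types}, and write $(w_\tau,p_\tau)$ for the corresponding pairs. For each type, the constant coefficient of $p_\tau$ tends to a nonzero limit as $s \to \infty$, namely $qh$, $1$ or $\delta q^2 h$.

It is convenient to use the coordinates $[f] = (\theta^{-1} f_0, f_1, f_2) \in K^3$. For a $\gamma$--pair $(w,p)$ we put
\begin{equation} \label{E:WP}
W = [w] = (u\gamma p_0,\, w_1,\, w_2) \quad \mbox{ and } \quad P = [v^{-1}p] = (v p_0,\, v^{-1}p_1,\, v^{-1}p_2).
\end{equation}
The coefficients of $w_\tau$ and $p_\tau$ are polynomials in $\theta$ of degree at most two, with fixed coefficients. Thus $W_\tau$ is totally moderate. Every conjugate of every entry of $P_\tau$ is moderate as well, with one exception: the first entry $vp_0$ at the identity embedding.

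\subsection{The lattice}

\begin{lemma} \label{lattice}
There is a fixed $\O_K$--lattice $\Lambda \subset K^3$ which contains every $W_\tau$ and every $P_\tau$. Each fixed element of $\Lambda$ is an $\O_K$--linear combination of the $W_\tau$ with totally moderate coefficients.
\end{lemma}

\begin{proof}
By \eqref{E:third} we need only consider $i = 1,2$. We have
\begin{align*}
u^{-2}\, W_{\gamma,1} &= \gamma^2\,(\theta/q,0,0) + \gamma\bar\gamma\,(q,q\theta,0) + \bar\gamma^2\,(0,q,0), \\
u^{-1}\, W_{\gamma,2} &= \gamma\,(1,-\theta/q^2,0) + \bar\gamma\,(0,1,-q^2).
\end{align*}
By the choice of $\kappa$, the vectors $\kappa(q,q\theta,0)$, $\kappa(0,q,0)$ and $\kappa(0,1,-q^2)$ are $\O_F$--combinations of the $W_\tau$ with fixed coefficients. Without the factor $\kappa$, these three vectors have determinant $-q^4$, which is a unit. It follows that $\kappa$ times each standard basis vector is a combination of the $W_\tau$ whose coefficients are totally moderate elements of $\O_K$.

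The entries of $W_{\gamma,i}$ and $P_{\gamma,i}$ are Laurent polynomials in $u$ and $v$ with coefficients in $\delta^{-2}\O_F$. Since $u \equiv v \equiv 1 \pmod{\kappa\delta^2}$, these vectors are congruent modulo $\kappa\O_K^3$ to their values at $u = v = 1$. Using $\gamma + \bar\gamma = 1$, we find that those values are
\begin{align*}
W^\circ_{\gamma,1} &= (\gamma,\bar\gamma,0), & P^\circ_{\gamma,1} &= (1,-1,0), \\
W^\circ_{\gamma,2} &= (\gamma,\bar\gamma-\gamma,-\bar\gamma), & P^\circ_{\gamma,2} &= (1,-2,1).
\end{align*}
Let $\Lambda$ be the $\O_K$--span of $\kappa\O_K^3$ and the six vectors $W^\circ_{\gamma,i}$. It contains the $W_\tau$. Since $\gamma_2 - \gamma_1 = 1/\delta$, we have
\[ P^\circ_{\gamma,i} = \delta\,(W^\circ_{\gamma_2,i} - W^\circ_{\gamma_1,i}), \]
so $\Lambda$ also contains the $P_\tau$.

Finally, a fixed element of $\Lambda$ differs from a fixed combination of the $W_\tau$ by a totally moderate element of $\kappa\O_K^3$. The first paragraph applies to this difference.
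\end{proof}

\subsection{Balancing}

Intersection numbers are symmetric, and this imposes a condition on the numbers of curves of each type. The next lemma will let us satisfy it.

\begin{lemma} \label{balance}
For all large $s$ there are totally positive $\mu_\tau \in \O_K$, with $\mu_\tau$ and $\mu_\tau^{-1}$ totally moderate, such that
\[ \sum_\tau \mu_\tau\, W_\tau \wedge P_\tau = 0 \quad \mbox{ in } \textstyle\bigwedge^2_K K^3 . \]
\end{lemma}

\begin{proof}
By linearity it suffices to arrange that $\sum \mu_\tau\, w_\tau \wedge p_\tau = 0$. We use the coordinates
\[ w \wedge p = (w_0p_1 - w_1p_0,\; w_0p_2 - w_2p_0,\; w_1p_2 - w_2p_1). \]
For the moment regard $\theta$ as a variable. Then $p^1,p^2,p^3$ have degrees $1,0,1$ in $\theta$, and $w^1,w^2,w^3$ have degrees $2,1,2$. Put $\Omega_\tau = w_\tau \wedge p_\tau$ if $i = 1,3$, and $\Omega_\tau = (1+\theta)^2\, w_\tau \wedge p_\tau$ if $i = 2$. Each $\Omega_\tau$ is a polynomial in $\theta$ of degree at most three, with coefficients in $F^3$.

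\begin{claim}
There are bases $E_1,E_2,E_3$ and $E'_1,E'_2,E'_3$ of $F^3$ such that the constant coefficient of $\Omega_{\gamma,i}$ is a totally positive multiple of $\bar\gamma E_i$, and its cubic coefficient is a totally positive multiple of $\gamma E'_i$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\pi(t)$ and $\pi'(t)$ be the constant and leading coefficients of $p^i$ as a polynomial in $\theta$. Up to nonzero factors in $F$, they are as follows.
\[
\begin{array}{c|ccc}
i & 1 & 2 & 3 \\ \hline
\pi & q-t & (q-t)(1-qt) & (q-t)(1-t) \\
\pi' & 1-qt & (1-qt)(q-t) & (1-qt)(1-t)
\end{array}
\]
By \eqref{E:pair}, the constant and leading coefficients of $w^i$ are
\[ u\bar\gamma\, \frac{t\,\pi(qt)}{1-t} \quad \mbox{ and } \quad u\gamma\, \frac{\pi'(t/q)}{1-t}. \]
Use the relations $\pi(q) = 0$ and $\pi'(1/q) = 0$ to eliminate $\pi_1$ and $\pi_1'$. The constant coefficient of $\Omega_{\gamma,i}$ is then
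\[ u\bar\gamma\, \big(-\pi_0^2,\;\; q^2\pi_0\pi_2,\;\; (1-q)\pi_0\pi_2 - q^3\pi_2^2\,\big), \]
and the cubic coefficient is
\[ u\gamma\, \big(-q\pi_0'^2 + (q^{-2} - q^{-1})\pi'_0\pi'_2,\;\; \pi'_0\pi'_2,\;\; -q^{-2}\pi_2'^2\,\big). \]
The vectors in parentheses are invertible linear functions of $(\pi_0^2, \pi_0\pi_2, \pi_2^2)$ and of $(\pi_0'^2, \pi'_0\pi'_2, \pi_2'^2)$, respectively. Define $E_i$ and $E_i'$ by evaluating them on the entries of the table. The omitted factors contribute squares, and $u$ is totally positive. The ratios $\pi_2/\pi_0$ are $0,1,q^{-1}$ and the ratios $\pi'_2/\pi'_0$ are $0,1,q$. In both cases they are distinct, so we have bases by the Vandermonde determinant.
\end{proof}

Now put $\theta = v^{-2}$ and fix an embedding $\sigma$. As $s \to \infty$, the vector $\Omega_\tau^\sigma/(1+\theta^\sigma)^3$ has a limit $L_\tau^\sigma$. If $\sigma$ is even, then $L_{\gamma,i}^\sigma$ is a positive multiple of $\bar\gamma E_i$. If $\sigma$ is odd, then $\gamma^\sigma = \bar\gamma$, and $L_{\gamma,i}^\sigma$ is a positive multiple of $\bar\gamma\,(E'_i)^\sigma$. Recall that $\bar\gamma$ takes both signs. So in either case there are real numbers $r_{\tau,\sigma} > 0$ with
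\[ \sum_\tau r_{\tau,\sigma} L_\tau^\sigma = 0, \]
and the three vectors $L^\sigma_{\gamma_1,i}$ form a basis of $\R^3$.

The field $K$ is dense in $K \otimes \R = \R^{2D}$. For the six types with $\gamma \neq \gamma_1$, choose fixed $\nu_\tau \in K$ with $\nu_\tau^\sigma$ close to $r_{\tau,\sigma}$ for every $\sigma$. Define the other three $\nu_\tau \in K$ by solving
\[ \sum_\tau \nu_\tau \Omega_\tau = 0 . \]
The determinant $\Delta$ of this linear system is a polynomial in $\theta$ of degree nine, and $\Delta^\sigma/(1+\theta^\sigma)^9$ has a nonzero limit for every $\sigma$. So the system can be solved for large $s$. If our approximations are close enough, then every $\nu_\tau^\sigma$ has a positive limit.

Put $\mu_\tau = M\Delta^2\nu_\tau$ if $i = 1,3$, and $\mu_\tau = M\Delta^2(1+\theta)^2\nu_\tau$ if $i = 2$, where $M$ is a positive integer. By Cramer's rule these are polynomials in $\theta$ with fixed coefficients in $K$, so a fixed $M$ makes them integral. Each $\mu_\tau^\sigma$ lies between fixed positive multiples of $1$ and of $(1+\theta^\sigma)^{20}$. This proves the lemma.
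\end{proof}

\section{Building the surface} \label{graph}

\subsection{Integer multiplicities}

The multiplicities $\mu_\tau$ lie in $K$, and we must convert them into numbers of curves. Identify $(K \otimes_\Q K) \otimes \R$ with the real square matrices indexed by embeddings, by sending $a \otimes b$ to $(a^\sigma b^{\sigma'})_{\sigma,\sigma'}$. For $\mu \in K$, the diagonal matrix $\diag(\mu)$ with entries $\mu^\sigma$ lies in $K \otimes_\Q K$. Indeed, it equals $\sum_i \mu e_i \otimes e_i^*$, where $(e_i)$ and $(e_i^*)$ are bases of $K$ that are dual under the trace form.

\begin{lemma} \label{squares}
Given $R \geq 1$, there are finitely many nonzero $\eta_j \in \O_K$, spanning $\O_K$ over $\Z$, and integers $M, A \geq 1$ with the following property. If $\mu \in \O_K$ is totally positive and the ratios of its conjugates are at most $R$, then
\[ M \diag(\mu) = \sum_j n_j\, \eta_j \otimes \eta_j \]
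for some integers $n_j$ with $1 \leq n_j \leq A \max_\sigma \mu^\sigma$.
\end{lemma}

\begin{proof}
A positive definite matrix lies in the interior of a cone spanned by finitely many matrices $\eta \otimes \eta$ with $\eta \in \R^{2D}$. We may take the $\eta$ in $\O_K$, since the directions of lattice vectors are dense. By compactness, a single finite family $(\eta_j)$ works for all diagonal matrices with entries in $[R^{-1},1]$. Enlarge this family so that it spans $\O_K$.

By compactness again, each of these diagonal matrices is a combination of the $\eta_j \otimes \eta_j$ with coefficients in some fixed interval $[\epsilon,\epsilon^{-1}]$. As $\max_\sigma \mu^\sigma \geq 1$, we can write $\diag(\mu)$ with real coefficients between $\epsilon$ and $\epsilon^{-1}\max_\sigma \mu^\sigma$.

Choose a subfamily of the $\eta_j \otimes \eta_j$ that is a basis of the symmetric tensors. Round the coefficients outside this subfamily to multiples of $1/M'$, and solve for the rest. If $M'$ is large, then no coefficient changes by more than $\epsilon/2$. The new coefficients are rational with bounded denominators, because $\diag(\O_K)$ is a finitely generated subgroup of $K \otimes_\Q K$.
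\end{proof}

Fix a $\Z$--basis of the lattice $\Lambda$ of Lemma \ref{lattice}, and so identify $\Lambda$ with $\Z^r$, where $r = 6D$. An element of $\Lambda$ is totally moderate exactly when its integer coordinates are moderate.

\begin{proposition} \label{list}
For all large $s$ there is a list of pairs $(w_c,p_c)$, $c = 1,\ldots,N$, with the following properties.
\begin{enumerate}
\item The number $N$ is moderate. Each $(w_c,p_c)$ is a multiple of one of the nine pairs $(w_\tau,p_\tau)$ by a totally moderate element of $\O_K$, and every type occurs.
\item The constant coefficient $p_{c,0}$ of $p_c$ is positive, and $p_{c,0}^{\pm1}$ is moderate.
\item Let $\mathbf W$ and $\mathbf P$ be the integer $N \times r$ matrices with rows $W_c$ and $P_c$. Then $\mathbf W^T \mathbf P$ is symmetric.
\item There is a moderate integer $N \times r$ matrix $\mathbf E$ with $\mathbf E^T \mathbf W = I$.
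\end{enumerate}
\end{proposition}

\begin{proof}
Take the $\mu_\tau$ from Lemma \ref{balance}. By Dirichlet's theorem there are units $\varepsilon_\tau$ such that every conjugate of $\mu_\tau/\varepsilon_\tau^2$ is within a fixed factor of the geometric mean of the conjugates of $\mu_\tau$. Thus $\varepsilon_\tau^{\pm1}$ and $\mu_\tau/\varepsilon_\tau^2$ are totally moderate. Lemma \ref{squares}, applied with a fixed $R$, gives moderate integers $n_{\tau,j} \geq 1$ such that
\[ M \diag(\mu_\tau/\varepsilon_\tau^2) = \sum_j n_{\tau,j}\, \eta_j \otimes \eta_j . \]
For each $\tau$ and $j$, put $n_{\tau,j}$ copies of $\pm\eta_j\varepsilon_\tau (w_\tau,p_\tau)$ on the list, choosing the sign so that $p_{c,0} > 0$. This gives (1). It also gives (2), since the constant coefficient of $p_\tau$ has a nonzero limit.

Property (3) says that the tensor $\sum_c (W_c \otimes P_c - P_c \otimes W_c)$ vanishes in $K^3 \otimes_\Q K^3$. Apply an embedding $\sigma$ to the first factor and an embedding $\sigma'$ to the second. The result is
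\[ \sum_\tau \Big( \sum_j n_{\tau,j}\, \eta_j^\sigma \eta_j^{\sigma'} \Big)\, \varepsilon_\tau^\sigma \varepsilon_\tau^{\sigma'}\, \big( W_\tau^\sigma \otimes P_\tau^{\sigma'} - P_\tau^\sigma \otimes W_\tau^{\sigma'} \big). \]
If $\sigma \neq \sigma'$, every inner sum vanishes. If $\sigma = \sigma'$, the expression is $M$ times the $\sigma$--conjugate of $\sum_\tau \mu_\tau W_\tau \wedge P_\tau$, which is zero.

By Lemma \ref{lattice}, each basis vector of $\Lambda$ is an $\O_K$--combination of the $\varepsilon_\tau W_\tau$ with totally moderate coefficients. Expand these coefficients in terms of the $\eta_j$. The basis vector is then an integer combination of the $W_c$ with moderate coefficients, which is (4).
\end{proof}

\subsection{The intersection matrix}

\begin{proposition} \label{matrix}
Suppose that $D$ exceeds a suitable absolute constant. Then for all large $s$ there is a symmetric $N \times N$ matrix $B$ of positive integers with $B\mathbf W = \mathbf P$.
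\end{proposition}

\begin{proof}
We have $\R^r = \Lambda \otimes \R = (\R^{2D})^3$. Among the $6D$ coordinates on the right, single out the first entry at the identity embedding. Let $\ell \in \R^r$ represent this coordinate functional, and let $e \in \R^r$ be the corresponding coordinate vector. Both are fixed, and $\ell \cdot e = 1$. Put
\[ \mathbf a = \mathbf W \ell, \qquad \mathbf b = \mathbf P \ell, \qquad \mathbf P' = \mathbf P - \mathbf b\, e^T . \]
By \eqref{E:WP}, the entries of $\mathbf a$ and $\mathbf b$ are $u\gamma\, p_{c,0}$ and $v\, p_{c,0}$. They are positive, and $\mathbf a_c^{\pm1}$ and $(\mathbf b_c/v)^{\pm1}$ are moderate. The discussion after \eqref{E:WP} shows that $\mathbf W$ and $\mathbf P'$ are moderate.

We start from the real symmetric matrix
\[ B_0 = \frac{\mathbf b\, \mathbf b^T}{\mathbf a \cdot \mathbf b}. \]
Since $N$ is moderate, so is $((\mathbf a \cdot \mathbf b)/v)^{\pm 1}$. Hence the entries of $B_0$ are at least $v$ divided by a positive moderate quantity. Symmetry of $\mathbf W^T \mathbf P$ gives
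\[ \mathbf b^T \mathbf W = \ell^T \mathbf P^T \mathbf W = \mathbf a^T \mathbf P = (\mathbf a \cdot \mathbf b)\, e^T + \mathbf a^T \mathbf P' . \]
Therefore
\[ \mathbf P - B_0 \mathbf W = \mathbf P' - \frac{\mathbf b\, \mathbf a^T \mathbf P'}{\mathbf a \cdot \mathbf b}, \]
which is moderate because the factors of $v$ cancel.

Round the entries of $B_0$ down to obtain a symmetric integer matrix $B_1$. Then $\mathbf R = \mathbf P - B_1 \mathbf W$ is a moderate integer matrix, and $\mathbf W^T \mathbf R$ is symmetric. We remove this error with a standard symmetric correction, as in Powell's update \cite{powell}:
\[ B = B_1 + \mathbf R \mathbf E^T + \mathbf E \mathbf R^T - \mathbf E\, (\mathbf W^T \mathbf R)\, \mathbf E^T . \]
This matrix is symmetric and integral. As $\mathbf E^T \mathbf W = I$,
\[ B \mathbf W = B_1 \mathbf W + \mathbf R + \mathbf E\,(\mathbf R^T \mathbf W - \mathbf W^T \mathbf R) = \mathbf P . \]

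Finally, $B - B_0$ is moderate. So there are a fixed $A$ and an absolute constant $C$ such that every entry of $B$ is at least
\[ A^{-1} v \rho^{-C} - A\rho^{C}. \]
Since $v = \rho^{D/2}$, this is positive for large $s$ provided that $D > 4C$.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem \ref{mainsurface}]
Choose $d_0$ so that Proposition \ref{matrix} applies whenever $[K:\Q] \geq d_0$. Fix one value of $s$ that is large enough for Propositions \ref{list} and \ref{matrix}.

Let $V_0$ and $V_1$ be two copies of $\{1,\ldots,N\}$, and join $c \in V_0$ to $c' \in V_1$ by $B_{cc'}$ edges. The resulting graph is connected, and every vertex has valence at least two. Choose any cyclic orders. If $(w_c,p_c)$ has type $(\gamma,i)$, then for either copy of $c$ we put
\[ x_c(n) = \langle w_c \rangle_n \quad \mbox{ and } \quad d_c(n) = d_\gamma(n), \]
for $n$ of the appropriate parities.

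The equation $B\mathbf W = \mathbf P$ says that $\sum_{c'} B_{cc'} w_{c'} = v^{-1}p_c$. Since $B$ is symmetric, it follows for both copies of $c$ that
\[ X_c(n) = \langle v^{-1} p_c \rangle_n . \]
So \eqref{E:widths} holds by Lemma \ref{recurrence}. The constant coefficient of $w_c$ is $g\,p_{c,0} > 0$, so $x_c(n) > 0$ for large $n$. Also $d_c(n) \geq 2$ for large $n$, and $d_c(n)$ grows exponentially.

Next choose $c \in V_0$ of a type $(\gamma,3)$. By \eqref{E:p3} we can write $v^{-1}p_c = (1-t)f$, with $f \in K[t]$ and $f_0 > 0$. Put
\[ \xi(n) = \langle f \rangle_{n+1} \in K . \]
Then
\[ \xi(n-1) - \xi(n+1) = \langle f \rangle_n - \langle f \rangle_{n+2} = \langle (1-t) f \rangle_n = X_c(n), \]
which is \eqref{E:xi}. Since $m_{n+1}/m_n \to 0$, we have $0 < \xi(n) < x_c(n)$ for large $n$.

Shift the index $n$ by a large even integer, so that all of these inequalities hold from the start. We now have a twisting system that satisfies the hypotheses of Proposition \ref{cover}, and the theorem follows.
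\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On the surface given by Theorem \ref{mainsurface}, take a short horizontal segment $I$ of rational length that starts at a marked point. There are no vertical saddle connections, so the first return map $T$ of the vertical flow to $I$ is a minimal interval exchange.

Each discontinuity of $T$ lies on a vertical leaf through a marked point or an endpoint of $I$. Its position in $I$ is therefore the real part of a period, plus possibly the length of $I$. Hence $T$ is defined over $K$.

The $k$ invariant subsets of the surface determine $k$ disjoint $T$--invariant subsets of $I$, each of positive length. Restricting Lebesgue measure to them and normalizing gives $k$ mutually singular invariant probability measures. By the ergodic decomposition, $T$ has at least $k$ ergodic ones.
\end{proof}

\end{document}
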